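\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sz}{\mathfrak{s}}

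\title{Arithmetic unlikely intersections in families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian scheme, arithmetic B\'ezout theorem, Gauss--Manin connection, greatest common divisor, unlikely intersection.}
\subjclass{11G10, 11G50, 14G40.}

\begin{document}

\begin{abstract}
Campagna and Dill conjectured that an unlikely intersection in a split torus, summed over all primes, is negligible compared with the arithmetic B\'ezout bound. We prove the corresponding statement, with multiplicities, for all abelian schemes without isotrivial factor over arithmetic bases of any dimension. For these families we also prove a g.c.d.\ bound of Silverman--Vojta type, with an arbitrary closed subscheme as target. Both results come from a general theorem on rational solutions of algebraic differential equations, which also settles the two open problems posed by Campagna and Dill.
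\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On the Legendre curve $y^2=x(x-1)(x-T)$, consider three points $P_2,P_3,P_5$ with abscissas $2,3,5$. They are defined over
\[
\Z\Bigl[T,\tfrac{1}{2T(T-1)},\sqrt{2(2-T)},\sqrt{6(3-T)},\sqrt{20(5-T)}\Bigr].
\]
Let $B_N$ be the largest quotient of this ring over which all three points are killed by $N$. No complex value of $T\neq0,1$ makes both $P_2$ and $P_3$ torsion \cite{St}, so $B_N\otimes\Q=0$. Over a finite field, however, every point is torsion. Write $b_N$ for the size of $B_N$, which is defined below and equals $\log|B_N|$ when $B_N$ is finite. The arithmetic B\'ezout theorem gives $b_N=O(N^4)$, and it does so already for two points. We will see that the third point forces
\begin{equation}\label{eq:legendre}
\lim_{N\to\infty}\frac{b_N}{N^4}=0.
\end{equation}

In characteristic $0$, the study of simultaneous torsion in families began with Masser and Zannier \cite{MZ} and led to the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. For g.c.d.\ statements over function fields, see \cite{GHT,BCT}. Results modulo a single large prime appear in \cite{BCMOS}.

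The model for a bound involving all primes at once is the inequality $\log\gcd(a^N-1,b^N-1)=o(N)$ of Bugeaud, Corvaja, and Zannier \cite{BCZ}, valid for multiplicatively independent integers $a,b$ and extended in \cite{CZ05,Le}. Silverman \cite{Si} derived analogues for abelian varieties from Vojta's conjecture. In all these statements, the base is a ring of $S$-integers and so has dimension $1$. Campagna and Dill \cite[Conjecture 1.4]{CD} proposed a version for subschemes of $\mathbb{G}_m^n$ of any dimension, and deduced the one-dimensional case from \cite{CZ05}. This article proves such a bound for non-isotrivial families of abelian varieties.

Throughout, $R$ is a finitely generated domain of characteristic $0$, with Krull dimension $d$ and fraction field $K$. Fixed generators embed $\cV=\Spec R$ in $\mathbb{A}^m_{\Z}$. Following \cite{CD}, the \emph{size} of a closed subscheme $\Spec R/I$, or of its ideal $I$, is
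\[
\sz(I)=\sum_{\cZ}\mult(\cZ)\deg(\cZ)\log p(\cZ).
\]
Here $\cZ$ ranges over the reduced irreducible components of positive characteristic $p(\cZ)$, the degree is taken in $\mathbb{P}^m$ over the prime field, and $\mult(\cZ)$ is the length of $R/I$ at the generic point of $\cZ$. If $R/I$ is finite, then $\sz(I)=\log|R/I|$.

Section \ref{sec:prelim} collects our tools. In particular, it introduces the \emph{weight} of an element of $R$, which bounds both its degree and its logarithmic height. In Section \ref{sec:complexity}, we attach a complexity $\cC$ to sections and to subgroup schemes of an abelian scheme $\cA$ over $R$. The kernel of $[N]$ has complexity of order $N^2$. Section \ref{sec:likely} proves a B\'ezout bound with multiplicities: every intersection considered here has size $O(\cC^d)$.

The main results are proved in Section \ref{sec:unlikely}. We say that an abelian variety $A$ over $K$ has \emph{no isotrivial factor} if $A_{\overline K}$ receives no non-zero homomorphism from an abelian variety defined over $\overline{\Q}$.

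\begin{thm}\label{thm:ULIB}
Let $\cA$ be a non-zero projective abelian scheme over $R$ whose generic fiber $A$ has no isotrivial factor. Let $\sigma\in\cA(R)$ lie in no proper algebraic subgroup of $A$. For every $\varepsilon>0$ there is a constant $C$ such that
\[
\sz(\sigma^{-1}\cH)\leq\varepsilon\,\cC(\cH)^d+C
\]
whenever $\cH$ is the kernel of finitely many endomorphisms of $\cA$ and $\cH_K$ has codimension greater than $d$ in $A$.
\end{thm}

This covers a subscheme of an abelian scheme over an arbitrary arithmetic base: one covers the subscheme by finitely many affine open sets and takes for $\sigma$ the tautological section. The next theorem allows any target.

\begin{thm}\label{thm:gcd}
Let $\cA$ be as in Theorem \ref{thm:ULIB}, let $\cY\subseteq\cA$ be a closed subscheme such that $\cY_K$ has codimension greater than $d$, and let $\varepsilon>0$. Then, for every $\gamma\in\cA(R)$ outside a finite union of cosets of proper algebraic subgroups of $A$, the ideal of $\gamma^{-1}\cY$ contains a non-zero element of weight at most $\varepsilon\,\cC(\gamma)$, and
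\[
\sz(\gamma^{-1}\cY)\leq\varepsilon\,\cC(\gamma)^d.
\]
If $\cY_K$ has codimension $d$, the same conclusions hold for $\gamma^{-1}\cY\cap\{c=0\}$, uniformly in the non-zero integers $c$ with $\log|c|\leq\cC(\gamma)$.
\end{thm}

Both theorems are deduced from Theorem \ref{thm:horizontal}, which involves no group at all. Roughly, it says the following. Suppose that a rational map from $\cV$ solves an algebraic differential equation with small coefficients. Then it meets a subvariety of codimension greater than $d$ only inside a hypersurface of negligible degree and height, unless the equation has an invariant subvariety.

For tori, this yields the conjectured bound of \cite{CD} for subschemes that lie in no coset of a proper subtorus (Corollary \ref{cor:torus}), and it solves Problems 1 and 2 of \cite[Section 5.3]{CD}. We do not prove the remaining cases of that conjecture, and we obtain no power saving.

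The proof combines two older ideas. One is Stepanov's method, as used in \cite{HK,CZ13}, where auxiliary functions vanish to high order along a differential equation. The other is to construct a linear relation with small coefficients and differentiate it, as Amoroso, Masser, and Zannier do in \cite{AMZ}.

For a non-isotrivial family, the differential equation lives only on the universal vector extension of $A$. There the target acquires $\dim A$ extra coordinates, and each differentiation raises the degree in them. We show that this degree costs nothing in height (Lemma \ref{lem:moderate}). We then choose auxiliary functions with pairwise distinct leading terms, so that the extra coordinates never have to be eliminated. The invariant subvarieties are classified by the jet argument of Pillay and Ziegler \cite{PZ}.

No form of the subspace theorem or of Vojta's conjecture is needed. In particular, we do not use the proof of the latter for points of bounded degree that OpenAI has recently announced (see \cite{HJ} for an account of one of its ingredients).

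\section{Preliminaries}\label{sec:prelim}

\subsection{Generalities}
Let $t_1,\dots,t_m$ be the chosen generators of $R$, numbered so that $t_1,\dots,t_{d-1}$ form a transcendence basis of $K$. Let $\partial_1,\dots,\partial_{d-1}$ be the corresponding partial derivatives on $K$.

The weight of a non-zero integer polynomial $P$ is $w(P)=\max\{\deg P,\log\lVert P\rVert_1\}$, and $w(0)=0$. The weight $w(f)$ of $f\in R$ is the least weight of a polynomial in $t_1,\dots,t_m$ that represents $f$. We have
\[
w(ff')\leq w(f)+w(f'),\qquad w(f_1+\dots+f_\rho)\leq\max_j w(f_j)+\log\rho.
\]
The weight of a vector is the largest weight of its entries.

\begin{lem}\label{lem:count}
There are $C_1,C_2>0$ such that, for all large $Q$, the number of elements of $R$ of weight at most $Q$ lies between $\exp(C_1Q^d)$ and $\exp(C_2Q^d)$. These elements span a $\Z$-module of rank at most $C_2Q^{d-1}$.
\end{lem}

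\begin{proof}
For $R_0=\Z[t_1,\dots,t_{d-1}]$ this is a direct count, which also gives the lower bound for $R$. Fix a basis of $K$ over the fraction field of $R_0$ that contains $1$. Choose a non-zero $b\in R_0$ such that multiplication by each $bt_i$ has a matrix over $R_0$. If $Q$ is an integer and $w(f)\leq Q$, then the coordinates of $b^Qf$ are polynomials in $R_0$ of weight $O(Q)$. The upper bounds follow.
\end{proof}

For $c\in\Z$, put $\delta(c)=d$ if $c=0$, and $\delta(c)=d-1$ otherwise.

\begin{lem}\label{lem:box}
For $0<\varepsilon\leq1$ there is a constant $C_\varepsilon$ with the following property. Let $D\geq1$, let $\rho$ be a positive integer, and let $M$ be large in terms of $\varepsilon$ and $\rho$. Suppose that $c\in\Z$ satisfies $|c|\leq\exp M$ and $\rho\geq C_\varepsilon D^{\delta(c)}$. Then for all $u_1,\dots,u_\rho\in R$ of weight at most $DM$ there is a relation
\[
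\sum_{j}(a_j+cb_j)u_j=0\qquad(a_j,b_j\in R)
\]
in which the $a_j$ are not all zero and have weight at most $\varepsilon M$.
\end{lem}

\begin{proof}
There are at least $\exp(C_1\rho(\varepsilon M/2)^d)$ vectors $(a_j)$ of weight at most $\varepsilon M/2$. The sums $\sum a_ju_j$ have weight at most $2DM$, so they take at most $\exp(C_2(2DM)^d)$ values. They span a $\Z$-module $F\subseteq\sum Ru_j$, and for $c\neq0$ we have $|F/cF|\leq\exp(C_2(2D)^{d-1}M^d)$. If $C_\varepsilon$ is large enough, two different vectors therefore give sums that agree modulo $cF$. Take their difference.
\end{proof}

We also use the \emph{geometric height} on $\overline K$ given by a polarized normal projective model of $K$ over $K\cap\overline\Q$. It vanishes on $\overline\Q$. If $A$ has no isotrivial factor, then over any finite extension of $K$ it has only finitely many points of bounded geometric N\'eron--Tate height \cite[Chapter 6]{La}.

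\subsection{Ultrapowers}\label{subsec:ultra}
Our theorems will be proved by contradiction along a sequence $M=(M_\nu)$ of real numbers tending to infinity. Fix a non-principal ultrafilter on the indices $\nu$. Ultrapowers are marked by a star, and ``almost all'' refers to this ultrafilter. Inequalities between sequences are understood for almost all $\nu$.

Call $f\in{}^*R$ \emph{small} if $w(f)\leq\varepsilon M$ for every real $\varepsilon>0$. The small elements form a ring. Let
\[
\cR\subseteq{}^*K
\]
be the localization of ${}^*R$ at its non-zero small elements. It is a domain containing $K$. It is stable under the $\partial_i$, because some fixed non-zero multiple of $\partial_i$ preserves $R$. An ideal $I\subseteq{}^*R$ satisfies $I\cR=\cR$ exactly when it contains a non-zero small element.

\begin{lem}\label{lem:unit}
Let $J\subseteq\cR$ be a finitely generated ideal. If for every real $\varepsilon>0$ it contains a non-zero element of ${}^*R$ of weight at most $\varepsilon M$, then $J=\cR$.
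\end{lem}

\begin{proof}
Write $J=I\cR$ with $I\subseteq{}^*R$ finitely generated. Then $I$ is the ultraproduct of ideals $I_\nu\subseteq R$. Clearing a small denominator shows that $I$ contains a non-zero element of weight at most $2\varepsilon M$, for every $\varepsilon$. If $f_\nu$ is a non-zero element of $I_\nu$ of least weight, then $(f_\nu)\in I$ is small, hence invertible in $\cR$.
\end{proof}

A point of projective space with values in a ring is the image of an idempotent matrix of rank one. Hence a sequence of $R$-points of a quasi-projective $R$-scheme defines a ${}^*R$-point, and so an $\cR$-point of the generic fiber. If the $\nu$-th point lies in a closed subscheme modulo $I_\nu$, then the ${}^*R$-point does so modulo the ultraproduct of the $I_\nu$.

\subsection{Universal vector extensions}\label{subsec:uve}
We recall some facts from \cite{MM}; see also \cite{BP}. Let $\pi:\cA^\natural\to\cA$ be the universal vector extension of an abelian scheme over $R$. It is functorial in $\cA$. As $R$ is affine, $\cA^\natural(R)\to\cA(R)$ is surjective. The affine bundle $\cA^\natural$ is the complement of the hyperplane at infinity $\Delta$ in a projective bundle $\overline{\cA}$ over $\cA$. The sections of $\cO(E\Delta)$ are the functions of degree at most $E$ on the fibers of $\pi$. On the generic fiber, $\Delta$ is nef, since the underlying vector bundle is an extension of trivial bundles. No proper algebraic subgroup of $A^\natural_{\overline K}$ surjects onto $A_{\overline K}$.

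The Gauss--Manin connection extends the $\partial_i$ to commuting derivations $\nabla_i$ of the structure sheaf of $A^\natural$, compatible with the group law. In a complex family we have $A^\natural_s=H_1(A_s,\C)/H_1(A_s,\Z)$, and the integral manifolds of the $\nabla_i$ are the images of flat sections of $H_1(A_s,\C)$. There are homomorphisms $\ell_i:A^\natural(K)\to\Lie A^\natural$, the logarithmic derivatives, such that translation by $x$ carries $\nabla_i$ to $\nabla_i+\ell_i(x)$.

\section{Complexity of sections and of subgroup schemes}\label{sec:complexity}

Let $\cA$ be a projective abelian scheme over $R$. The groups $\cA(R)$ and $\End\cA$ are finitely generated. Fix norms on $\cA(R)\otimes\mathbb R$ and $(\End\cA)\otimes\mathbb R$.

\begin{defn}
The \emph{complexity} of $\gamma\in\cA(R)$ is $\cC(\gamma)=1+\lVert\gamma\rVert^2$. If $\cH$ is the kernel of finitely many endomorphisms, then $\cC(\cH)$ is the minimum of $1+\max_i\lVert\Phi_i\rVert^2$ over all presentations $\cH=\ker(\Phi_1,\dots,\Phi_s)$.
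\end{defn}

Let $\cL$ be a symmetric, rigidified, very ample line bundle on $\cA$. We use the same letter for its pull-back to $\overline\cA$. Choose $a\geq1$ such that $\cL^{a-1}(\Delta)$ is very ample, and put $\cM=\cL^{ab}(b\Delta)$. We take $b$ so large that the positive powers of $\cM$ have no higher cohomology, and that the section ring of $\cM$ is generated by elements $X_0,\dots,X_N$ of degree one.

These coordinates attach to $x\in\cA^\natural(R)$ a direct summand of rank one in $R^{N+1}$. Let $w(x)$ be the least $Q$ such that this summand is generated by vectors of weight at most $Q$. Fix $\tilde\gamma_1,\dots,\tilde\gamma_n\in\cA^\natural(R)$, and write $\xi_p=\sum p_j\tilde\gamma_j$ for $p\in\Z^n$.

\begin{lem}\label{lem:quadratic}
There is a constant $C_0$ such that $w(\xi_p)\leq C_0(1+\lVert p\rVert_\infty^2)$ for all $p$.
\end{lem}

\begin{proof}
Let $\theta$ run through a finite set of sections generating $\cL^{ab}$ on $\cA$. By the theorem of the cube, $X_i(x+y)\,\theta(\pi x-\pi y)$ is a section of $\cL^{2ab}\boxtimes\cL^{2ab}$ on $\cA^\natural\times\cA^\natural$. It has degree at most $b$ along the fibers of $\pi$ in each variable, so it extends to a section of $\cM^2\boxtimes\cM^2$. By the K\"unneth formula, it is a form $G_{i,\theta}$ of bidegree $(2,2)$ in the coordinates.

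Let $u$ and $u'$ run through generators of the summands attached to $x$ and $y$. Then the vectors $(G_{i,\theta}(u,u'))_i$ generate the summand attached to $x+y$, as one checks locally. Hence
\[
w(x+y)\leq2w(x)+2w(y)+O(1).
\]
An integer vector of norm at most $2^{j+1}$ is the sum of two integer vectors of norm at most $2^j$. The lemma follows by induction on $j$.
\end{proof}

Take for the $\tilde\gamma_j$ lifts of generators of $\cA(R)$, and evaluate homogeneous equations for the preimage of $\cY$ in $\overline\cA$. Since $\sigma^{-1}\cH=\bigcap_i(\Phi_i\sigma)^{-1}(0)$, we obtain the following.

\begin{cor}\label{cor:generators}
For fixed $\cY$ and $\sigma$, the ideals of $\gamma^{-1}\cY$ and $\sigma^{-1}\cH$ are generated by elements of weight $O(\cC(\gamma))$ and $O(\cC(\cH))$ respectively.
\end{cor}

In the next lemma, it is essential that the main term does not depend on $E$.

\begin{lem}\label{lem:moderate}
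There is a constant $C$ with the following property. Let $D\geq1$ and $E\geq0$, and let $F_1,\dots,F_\rho$ be sections of $\cM^D(E\Delta)$ on $\overline\cA_K$. Then for every $p$, the vector $(F_j(\xi_p))_j$ is proportional to a vector in $R^\rho$ of weight at most
\[
CD\lVert p\rVert_\infty^2+O(1).
\]
The implied constant depends on the $F_j$ but not on $p$.
\end{lem}

\begin{proof}
We have $\cM^D(E\Delta)=\cL^{D_1}(E_1\Delta)$ with $D_1=abD$ and $E_1=bD+E$. Choose a positive integer $q$ such that $\kappa=2aq^2D$ satisfies $b\kappa\geq E_1$. Write $p=qp'+p''$ with $\lVert p'\rVert_\infty\leq\lVert p\rVert_\infty/q$ and $\lVert p''\rVert_\infty<q$. There are finitely many choices for $p''$, so we may fix it.

The map $\tau(x)=qx+\xi_{p''}$ is an affine isomorphism on each fiber of $\pi$. Thus the $\tau^*F_j$ are sections of $\cL'(E_1\Delta)$, where $\cL'$ is a line bundle on $A$ algebraically equivalent to $\cL^{q^2D_1}$. Since $b\kappa=2q^2D_1$,
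\[
\cM^\kappa\otimes\cL'(E_1\Delta)^{-1}
=\cL^{a-1}(\Delta)^{\otimes(b\kappa-E_1)}\otimes\cL^{(a-1)E_1}\otimes\bigl(\cL^{2q^2D_1}\otimes\cL'^{-1}\bigr).
\]
The last factor is geometrically a translate of $\cL^{q^2D_1}$, so the whole product is globally generated. Among finitely many generating sections, choose $G$ with $G(\xi_{p'})\neq0$.

The sections $G\cdot\tau^*F_j$ are forms of degree $\kappa$ in $X_0,\dots,X_N$. Their values at $\xi_{p'}$ are proportional to the $F_j(\xi_p)$. After clearing a fixed denominator, these values have weight at most
\[
\kappa\,w(\xi_{p'})+O(1)\leq2aC_0D\lVert p\rVert_\infty^2+O(1).\qedhere
\]
\end{proof}

Lemma \ref{lem:moderate} remains true if $A$ and the $\tilde\gamma_j$ are only given over $K$. Indeed, they extend over some $R[1/f]$, and clearing powers of $f$ multiplies the weight of a vector by at most a constant.

\section{The size of likely intersections}\label{sec:likely}

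\begin{prop}\label{prop:bezout}
There is a constant $C=C(\cV)$ with the following property. Let $M,M'\geq1$. If an ideal $I\subseteq R$ is generated by elements of weight at most $M$ and contains a non-zero element $f$ of weight at most $M'$, then
\[
\sz(I)\leq CM'M^{d-1}.
\]
\end{prop}

With $M'=M$, this gives the benchmark $O(\cC^d)$ by Corollary \ref{cor:generators}. It also gives \cite[Conjecture 1.3]{CD}, since the equations of a subgroup scheme of $\mathbb G_m^n$ have weight bounded linearly in its complexity.

\begin{proof}
For an integral closed subscheme $W\subseteq\mathbb A^m_\Z$, let $h(W)$ be the height of its projective closure with respect to $\cO(1)$ with the Fubini--Study metric. We use three facts from \cite[Section 3]{BGS}. The height is non-negative. It equals $\deg(W)\log p$ if $W$ has characteristic $p$. Finally, the divisor of a form $g$ on the closure $\overline W$ has height
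\[
h(W)\deg g+\int_{\overline W(\C)}\log\lVert g\rVert\,c_1(\cO(1))^{\dim W-1}.
\]
Put $s(W)=h(W)+\deg W_\Q$, and extend $s$ linearly to cycles. For an integer polynomial $g$ that does not vanish on $W$, these facts give
\begin{equation}\label{eq:cut}
s(\dv g|_W)\leq2w(g)s(W).
\end{equation}

Let $\tilde I$ be the preimage of $I$ in the polynomial ring. Define
\[
\Sigma(W)=\sum_{\cZ\subseteq W}e(\tilde I,\cO_{W,\cZ})\,h(\cZ),
\]
where $\cZ$ is as in the definition of $\sz(I)$ and $e$ denotes the Hilbert--Samuel multiplicity. Extend $\Sigma$ linearly as well. In a Cohen--Macaulay local ring, the colength of an ideal primary to the maximal ideal is at most its multiplicity \cite[\S14 and Theorem 17.11]{Mat}. So $\sz(I)\leq\Sigma(\mathbb A^m_\Z)$.

If $\tilde I$ vanishes on $W$, then the only possible term is $\cZ=W$, and $\Sigma(W)\leq s(W)$. Otherwise, let $g\in\tilde I$ be non-zero on $W$, and write $\cO=\cO_{W,\cZ}$. The module $(\tilde I^j,g)\cO/\tilde I^j\cO$ is a quotient of $\cO/\tilde I^{j-1}\cO$, whence $e(\tilde I,\cO)\leq e(\tilde I,\cO/g\cO)$. The additivity formula for multiplicities now gives
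\[
\Sigma(W)\leq\Sigma(\dv g|_W).
\]

Starting from $\mathbb A^m_\Z$, we cut each component in this way until $\tilde I$ vanishes on it. We choose $g$ as follows:
\begin{itemize}
\item one of finitely many fixed equations of $\cV$, if $W\not\subseteq\cV$;
\item a representative of $f$ of weight at most $M'$, if $W=\cV$;
\item a representative of a generator of $I$ of weight at most $M$, if $W\subsetneq\cV$.
\end{itemize}
Each step lowers the dimension. A chain of steps ending in a non-empty component therefore has length at most $m+1$. It contains at most one step of the second kind and at most $d-1$ of the third. The proposition follows from \eqref{eq:cut}.
\end{proof}

\section{The size of unlikely intersections}\label{sec:unlikely}

By Proposition \ref{prop:bezout}, it is enough to find one non-zero small element in the ideal of the intersection. We work in the setting of Section \ref{subsec:ultra}, where this means showing that the intersection becomes empty over $\cR$.

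\subsection{Solutions of algebraic differential equations}

Let $k\subseteq\cR$ be a subfield that contains $K$ and is stable under the $\partial_i$. Let $\overline X$ be an integral projective $k$-scheme, $L$ an ample line bundle on it, and $\Delta$ an effective nef Cartier divisor, possibly zero. Assume that $X=\overline X\setminus\Delta$ is smooth and carries commuting derivations $\nabla_1,\dots,\nabla_{d-1}$ of $\cO_X$ that extend the $\partial_i$ on $k$.

\begin{defn}
A closed subset of $X$ is \emph{invariant} if its radical ideal sheaf is stable under the $\nabla_i$. A point $\xi\in X(\cR)$ is \emph{horizontal} if $\partial_i\circ\xi^*=\xi^*\circ\nabla_i$ for all $i$. It is \emph{moderate} if there is a real constant $C$ such that, for all integers $D\geq1$ and $E\geq0$, the values at $\xi$ of any finite family of sections of $L^D(E\Delta)$ are proportional to a vector over ${}^*R$ of weight at most $CDM$.
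\end{defn}

\begin{thm}\label{thm:horizontal}
Let $\xi\in X(\cR)$ be horizontal and moderate, and let $c\in{}^*\Z$ satisfy $|c|\leq\exp M$. Let $Y\subseteq X$ be a closed subset of codimension greater than $\delta(c)$ that meets no invariant closed subset other than $X$. Then $\xi(\Spec\cR/c\cR)$ is disjoint from $Y$.
\end{thm}

We first construct the auxiliary functions. Suppose that $Y$ is irreducible, with generic point $\eta$, and lies in no invariant closed subset other than $X$. Let $(\cO,\mathfrak m)$ be the local ring of $X$ at $\eta$. The kernel of the Taylor homomorphism
\[
\cO\to k(Y)[[T_1,\dots,T_{d-1}]],\qquad F\mapsto\sum_\alpha(\nabla^\alpha F)(\eta)\frac{T^\alpha}{\alpha!}
\]
is a prime ideal stable under the $\nabla_i$. It defines an invariant subvariety containing $Y$, so it is zero.

Order the multi-indices by total degree and then lexicographically. Every non-zero $F\in\cO$ thus has a \emph{leading exponent}, namely the least $\alpha$ with $\nabla^\alpha F\notin\mathfrak m$. By the Leibniz rule, multiplying $F$ by a unit $u$ does not change $\alpha$ and multiplies $(\nabla^\alpha F)(\eta)$ by $u(\eta)$. Hence sections of line bundles have leading exponents too, and the leading coefficient is a section of the same bundle on $Y$.

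\begin{lem}\label{lem:exponents}
Let $r$ be the codimension of $Y$. There is $C'>0$ such that, for infinitely many $D$, the sections in $\bigcup_{E\geq0}H^0(\overline X,L^{2D}(E\Delta))$ have at least $C'D^r$ different leading exponents.
\end{lem}

\begin{proof}
Let $\overline Y$ be the closure of $Y$, with its reduced structure. Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz} shows the following for all large $D$ and all $E\geq0$. Every section of $L^D(E\Delta)$ on $\overline Y$ extends to $\overline X$, and
\[
h^0(\overline Y,L^D(E\Delta))=\chi(D,E)
\]
for a non-zero polynomial $\chi$. Let $\lambda(D)$ be the leading coefficient of $\chi$ as a polynomial in $E$.

Choose $b$ and $y_0,\dots,y_r\in H^0(\overline X,L^b)$ such that $y_0(\eta)\neq0$ and $y_1/y_0,\dots,y_r/y_0$ form a regular system of parameters of $\cO$. Let $D$ be a large multiple of $b$. Multiply the monomials of degree $D/b$ in the $y_i$ by lifts of a basis of $H^0(\overline Y,L^D(E\Delta))$. The graded ring of $\cO$ is a polynomial ring over $k(Y)$, so these products are linearly independent over $k$. Thus
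\begin{equation}\label{eq:lower}
h^0(\overline X,L^{2D}(E\Delta))\geq\binom{D/b+r}{r}\chi(D,E).
\end{equation}

We may assume that only a finite number $\rho$ of leading exponents occur for this $D$. The $\nabla_i$ have poles of bounded order along $\Delta$. Hence there is $E_0$, independent of $E$, such that $\nabla^\alpha$ raises pole orders by at most $E_0$ for each of these exponents $\alpha$.

Filter $H^0(\overline X,L^{2D}(E\Delta))$ by leading exponent. Taking leading coefficients embeds each graded piece $k$-linearly into $H^0(\overline Y,L^{2D}((E+E_0)\Delta))$. So
\begin{equation}\label{eq:upper}
h^0(\overline X,L^{2D}(E\Delta))\leq\rho\,\chi(2D,E+E_0).
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:upper} and letting $E\to\infty$, we find
\[
\rho\geq\binom{D/b+r}{r}\frac{\lambda(D)}{\lambda(2D)}.
\]
The last quotient has a positive limit as $D\to\infty$.
\end{proof}

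\begin{proof}[Proof of Theorem \ref{thm:horizontal}]
Suppose that $\xi(\Spec\cR/c\cR)$ meets $Y$. Replace $Y$ by a minimal closed subset that it meets. Then $Y$ is irreducible, its codimension $r$ exceeds $\delta(c)$, and the intersection consists of the generic point $\eta$ alone. Let $J\subseteq\cR$ be generated by $c$ and the ideal of $\xi^{-1}Y$. This ideal is proper and finitely generated.

Fix $0<\varepsilon\leq1$. Lemma \ref{lem:exponents} provides, for arbitrarily large $D$, sections $F_1,\dots,F_\rho$ of some $L^{2D}(E\Delta)$ with pairwise distinct leading exponents $\alpha_1,\dots,\alpha_\rho$ and with $\rho\geq C'D^r$. As $\xi$ is moderate, their values are proportional to a vector of weight at most $2CDM$, where we may take $C\geq1$. Since $r>\delta(c)$, we can choose $D$ with $\rho\geq C_\varepsilon(2CD)^{\delta(c)}$. Applying Lemma \ref{lem:box} at almost every index $\nu$ gives
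\begin{equation}\label{eq:relation}
\sum_j(a_j+cb_j)\,\xi^*F_j=0,
\end{equation}
where $a_j,b_j\in{}^*R$, and the $a_j$ are not all zero and have weight at most $\varepsilon M$.

Among the indices $j$ with $a_j\neq0$, let $j_0$ be the one with the least leading exponent $\alpha=\alpha_{j_0}$. We claim that $a_{j_0}\in J$.

It suffices to check this in $\cR_{\mathfrak q}$ for each prime $\mathfrak q\supseteq J$. We have $\xi(\mathfrak q)=\eta$, so $\xi^*:\cO\to\cR_{\mathfrak q}$ is a local homomorphism. It commutes with the derivations and maps $\mathfrak m$ into $J_{\mathfrak q}$. Trivialize the line bundle at $\eta$, so that $F_j\in\cO$. Now apply $\partial^\alpha$ to \eqref{eq:relation}. The $\partial_i$ kill $c$, so we get
\[
\sum_j\ \sum_{\beta+\beta'=\alpha}\binom{\alpha}{\beta}\,(\partial^{\beta'}a_j)\,\xi^*(\nabla^\beta F_j)\in J_{\mathfrak q}.
\]
In a term with $a_j\neq0$, the index $\beta$ strictly precedes $\alpha_j$ unless $j=j_0$ and $\beta=\alpha$. All the other terms therefore lie in $J_{\mathfrak q}$, and so does $a_{j_0}\,\xi^*(\nabla^\alpha F_{j_0})$. As $\nabla^\alpha F_{j_0}$ is a unit of $\cO$, the claim follows.

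Since $\varepsilon$ was arbitrary, Lemma \ref{lem:unit} gives $J=\cR$, a contradiction.
\end{proof}

\subsection{Invariant subvarieties of the universal vector extension}

In this subsection, $A$ is an abelian variety over $K$ with no isotrivial factor, and $\nabla$ is the Gauss--Manin connection. The following statement is a form of the structure theory of the Manin kernel \cite{Bu,Hr,PZ}. We include a proof.

\begin{prop}\label{prop:invariant}
Let $W\subsetneq A^\natural_{\overline K}$ be an irreducible closed subvariety that is invariant under $\nabla$. Then $\pi(W)$ is a translate of a proper abelian subvariety by a torsion point.
\end{prop}

\begin{proof}
Let $G$ be the stabilizer of $W$ and put $B=\pi(G)$. Since $G\neq A^\natural_{\overline K}$, we have $B\neq A_{\overline K}$. Let $\psi:A_{\overline K}\to A'=A_{\overline K}/B$ be the quotient map. It is enough to show that $\psi\pi(W)$ is a torsion point.

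For a smooth point $x\in W$, let $\jmath_n(x)$ be the ideal of $W-x$ in $\cO_{A^\natural,0}/\mathfrak m_0^n$. This defines a morphism $\jmath_n$ from the smooth locus of $W$ to a Grassmannian. If $\jmath_n(x)=\jmath_n(x')$ for all $n$, then $W-x=W-x'$. By Noetherianity, we can fix $n$ such that $\jmath_n(x)=\jmath_n(x')$ implies $x-x'\in G$.

Spread everything out over a smooth connected complex variety $S$, shrinking $S$ as needed. Let $V_s$ be the closure of the image of $\jmath_n$ over $s\in S$. The map $\psi\pi$ on $W_s$ is constant on the fibers of $\jmath_n$, so it factors through a rational map $V_s\dashrightarrow A'_s$.

Parallel transport from $s$ to $s'$ is an isomorphism of analytic groups $A^\natural_s\to A^\natural_{s'}$ that carries $W_s$ to $W_{s'}$. On the finite-dimensional algebras $\cO/\mathfrak m_0^n$, it induces a linear isomorphism. Therefore $V_s$ and $V_{s'}$ are isomorphic as \emph{algebraic} varieties.

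Let $A''\subseteq A'$ be the abelian subvariety generated by the differences of points of $\psi\pi(W)$. Every $A''_s$ is a quotient of the Albanese variety of a desingularization of $V_s$, which does not depend on $s$. So the $A''_s$ fall into countably many isomorphism classes, and $A''$ is isotrivial. Thus $A''=0$, and $\psi\pi(W)$ is a single point $z$.

It remains to see that $z$ is torsion. Let $\Lambda$ be the monodromy representation of $\pi_1(S)$ on $H_1(A'_s,\Z)$. We view elements of $\Lambda_\C$ as flat sections over the universal cover of $S$. Let $U\subseteq\Lambda_\C$ be the subrepresentation of those whose image in $\Lie A'$ vanishes identically. By the Hodge decomposition, $U\cap\overline U=0$.

The image of $W$ in $A'^\natural$ is stable under parallel transport and lies above $z$. Hence some $v\in\Lambda_\C$ maps to a logarithm of $z$ everywhere. For $g\in\pi_1(S)$, we then have $gv-v\in\lambda_g+U$, where the cocycle $\lambda_g\in\Lambda$ describes the monodromy of this logarithm.

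The class of $\lambda$ vanishes in $H^1(\pi_1(S),\Lambda_\C/U)$. As $\lambda$ is real, it also vanishes in $H^1(\pi_1(S),\Lambda_\C/\overline U)$. The map $\Lambda_\C\to\Lambda_\C/U\oplus\Lambda_\C/\overline U$ is injective, and it splits because $\Lambda_\C$ is semisimple \cite[Th\'eor\`eme 4.2.6]{De}. So the class of $\lambda$ in $H^1(\pi_1(S),\Lambda)$ is torsion, and a non-zero multiple of $z$ has a single-valued logarithm. By Manin's theorem of the kernel \cite{Ma,An}, such a section of an abelian scheme without isotrivial factor is torsion.
\end{proof}

Call $\gamma=(\gamma_\nu)\in A({}^*K)$ \emph{generic} if no coset $\gamma_0+B$, with $\gamma_0\in A(K)$ and $B\subsetneq A$ an algebraic subgroup, contains $\gamma_\nu$ for almost all $\nu$.

\begin{prop}\label{prop:key}
Let $\tilde\gamma_1,\dots,\tilde\gamma_n\in A^\natural(K)$, and let $p\in{}^*\Z^n$ satisfy $\lVert p\rVert_\infty^2=O(M)$. Suppose that $\xi=\sum p_j\tilde\gamma_j$ belongs to $A^\natural(\cR)$ and that $\gamma=\pi\xi$ is generic. If $c\in{}^*\Z$ and $|c|\leq\exp M$, then $\gamma(\Spec\cR/c\cR)$ meets no closed subset of $A$ of codimension greater than $\delta(c)$.
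\end{prop}

\begin{proof}
The $p_j$ are small, so $k=K(p_1,\dots,p_n)$ consists of quotients of small elements and lies in $\cR$. Take $X=A^\natural_k$, with the compactification of Section \ref{subsec:uve} and $L=\cM$. Equip $X$ with the derivations
\[
\nabla_i^\xi=\nabla_i+\sum_jp_j\ell_i(\tilde\gamma_j).
\]
They are defined over $k$. Over ${}^*K$ they are obtained from the $\nabla_i$ by translation by $\xi$, so they commute and $\xi$ is horizontal. Sections over $k$ are $k$-linear combinations of sections over $K$, so $\xi$ is moderate by Lemma \ref{lem:moderate}. By Theorem \ref{thm:horizontal}, it suffices to show that $X$ has no non-empty proper invariant closed subset.

Suppose that it has one. Let $\overline k$ be the algebraic closure of $k$ in ${}^*\overline K$, and let $Z$ be an irreducible component of that subset over $\overline k$. In characteristic $0$, the component $Z$ is again invariant. By \L o\'s's theorem, $Z$ is given by a sequence of irreducible subvarieties $Z_\nu\subsetneq A^\natural_{\overline K}$ that are invariant under the $\nabla_i+\ell_i(\xi_\nu)$. Proposition \ref{prop:invariant} applies to $Z_\nu-\xi_\nu$ and gives
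\[
\pi(Z_\nu)=\gamma_\nu+\tau_\nu+B_\nu,
\]
where $\tau_\nu$ is torsion and $B_\nu$ is a proper abelian subvariety.

It follows that $\pi(Z)$ is a translate of a proper abelian subvariety $B$ of $A_{\overline k}$. Every such $B$ is defined over $\overline K$, so $B_\nu=B$ for almost all $\nu$. If $\psi$ is the quotient map by $B$, then the sequence $\psi(\gamma_\nu+\tau_\nu)$ defines a point with coordinates in $\overline k$.

The elements of ${}^*\overline K$ of bounded geometric height form an algebraically closed field. It contains $K$ and ${}^*\Z$, hence $\overline k$. Therefore $\psi\gamma_\nu$ has bounded geometric N\'eron--Tate height, and takes a single value for almost all $\nu$. So almost all $\gamma_\nu$ lie in one coset of $B$. Being $K$-rational, they lie in one coset of the intersection of the conjugates of $B$ over $K$. This contradicts the genericity of $\gamma$.
\end{proof}

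\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:gcd}]
We treat both cases at once by taking $c=0$ in the first. By Corollary \ref{cor:generators} and Proposition \ref{prop:bezout}, the bound on the size follows from the assertion about weights, applied with a smaller $\varepsilon$. Suppose that this assertion fails.

There are countably many cosets $\gamma_0+B$. So we can choose counterexamples $(\gamma_\nu,c_\nu)$ such that each coset of a proper subgroup contains $\gamma_\nu$ for only finitely many $\nu$. Then $M_\nu=\cC(\gamma_\nu)$ tends to infinity and $\gamma$ is generic. Lifting generators of $\cA(R)$ to $\cA^\natural(R)$, we obtain a point $\xi$ above $\gamma$ as in Proposition \ref{prop:key}.

Let $I$ be the ultraproduct of the ideals of $\gamma_\nu^{-1}\cY\cap\{c_\nu=0\}$. Then $c\in I$, and $\gamma$ maps $\Spec\cR/I\cR$ into $\cY_K$. Proposition \ref{prop:key} forces $I\cR=\cR$. So $I$ contains a non-zero small element, contrary to the choice of the $(\gamma_\nu,c_\nu)$.
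\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ULIB}]
There are only finitely many $\cH$ of bounded complexity. Consider a sequence $\cH_\nu$ as in the theorem with $M_\nu=\cC(\cH_\nu)\to\infty$, and let $I$ be the ultraproduct of the ideals of $\sigma^{-1}\cH_\nu$. By Corollary \ref{cor:generators} and Proposition \ref{prop:bezout}, it is enough to prove that $I\cR=\cR$.

Fix finitely many surjections $\varpi_j:A\to A_j$ onto simple abelian varieties over $K$, with finite common kernel. Write $\cH_\nu$ as the kernel of endomorphisms $\Phi_i$ with $\lVert\Phi_i\rVert^2\leq M_\nu$. Choose a maximal family of pairs $(i,j)$ for which
\[
\Psi_\nu=(\varpi_j\Phi_i)_{(i,j)}:A\to A'=\prod_{(i,j)}A_j
\]
is surjective. By maximality and simplicity, every $\varpi_j\Phi_i$ vanishes on the identity component of $\ker\Psi_\nu$. Thus $\dim A'$ is the codimension of $(\cH_\nu)_K$, which exceeds $d$.

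The family has at most $\dim A$ members, so the list of the indices $j$ is the same for almost all $\nu$. Hence $\gamma=(\Psi_\nu\sigma)$ is the image of the tuple $(\Phi_i\sigma)$ under one fixed homomorphism from a power of $A$ to $A'$. Lift the $\Phi_i\sigma$ to $\cA^\natural(R)$ as in the previous proof, and apply the induced map on universal vector extensions. This gives $\xi\in A'^\natural(\cR)$ above $\gamma$, of the form required in Proposition \ref{prop:key}. Moreover, $\gamma$ is zero modulo $I\cR$.

If $\gamma$ is generic, Proposition \ref{prop:key} with $c=0$ and target $\{0\}\subseteq A'$ gives $I\cR=\cR$. Otherwise, there are a surjection $\psi$ from $A'$ onto a non-zero abelian variety over $K$ and a $K$-point $z$ such that $\psi\Psi_\nu\sigma=z$ for almost all $\nu$. The hypothesis on $\sigma$ shows that $z\neq0$. But $z=\psi\gamma$ becomes zero over the $K$-algebra $\cR/I\cR$, so this algebra is trivial.
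\end{proof}

To deduce \eqref{eq:legendre}, let $\cA$ be the cube of the Legendre curve and $\sigma=(P_2,P_3,P_5)$, so that $d=2$. The field of definition of $P_a$ is a quadratic extension of $\Q(T)$ ramified at $T=a$, whereas torsion fields are unramified outside $T=0,1,\infty$. So no $P_a$ is torsion. The Galois group changes the signs of the three points independently, so they are linearly independent. Theorem \ref{thm:ULIB} now applies to $\cH=\ker[N]$.

\subsection{Application to powers of the multiplicative group}

\begin{cor}\label{cor:torus}
Let $x=(x_1,\dots,x_n)$ be units of $R$ such that $x^\lambda$ is transcendental for every non-zero $\lambda\in\Z^n$. Let $\varepsilon>0$ and let $M$ be sufficiently large. Suppose that $c\in\Z$ satisfies $|c|\leq\exp M$, and that $\lambda_1,\dots,\lambda_s\in\Z^n$ have norm at most $M$ and span a lattice of rank greater than $\delta(c)$. Then
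\[
\sz\bigl((c,\,x^{\lambda_1}-1,\dots,x^{\lambda_s}-1)\bigr)\leq\varepsilon M^d.
\]
\end{cor}

\begin{proof}
As before, we take a sequence of such ideals with ultraproduct $I$, and we must show that $I\cR=\cR$. We may assume that $\lambda_1,\dots,\lambda_r$ are linearly independent, where $r=\delta(c)+1$. Let $k$ be generated over $K$ by their entries. On $X=\mathbb P^r_k$, with affine coordinates $Y_j$, $L=\cO(1)$ and $\Delta=0$, put
\[
\nabla_iY_j=\Bigl(\sum_l\lambda_{jl}\frac{\partial_ix_l}{x_l}\Bigr)Y_j.
\]
The point $\xi=(x^{\lambda_1},\dots,x^{\lambda_r})$ is horizontal and moderate. Theorem \ref{thm:horizontal} finishes the proof, unless $(1,\dots,1)$ lies in a proper invariant closed subset.

In that case, $k[Y_1^{\pm1},\dots,Y_r^{\pm1}]$ has a non-zero proper ideal stable under the $\nabla_i$. Choose in it a non-zero element with the fewest monomials, scaled to have constant term $1$. Its derivatives have fewer monomials, so they vanish. Hence it has a non-zero term $aY^\chi$ with $\chi\neq0$ that is killed by all $\nabla_i$.

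Put $\mu=\sum\chi_j\lambda_j\neq0$. Then $ax^\mu$ is killed by all $\partial_i$. Since $a\in k$, the geometric height of $x^\mu$ is bounded. By the hypothesis on $x$, only finitely many exponents have this property, so $\mu$ does not depend on $\nu$. Thus $x^\mu-1$ is a non-zero small element of $I$.
\end{proof}

Take $R=\Z[T,1/(T^3-T)]$. With $x=(T,T+1,T-1)$ and $c=0$, we get
\[
\log\bigl|\Z[T]/(T^N-1,(T+1)^N-1,(T-1)^N-1)\bigr|=o(N^2).
\]
With $x=(T,T+1)$ and $c=a^{N'}-1$ for a fixed integer $a\neq0,\pm1$, we get
\[
\log\bigl|\Z[T]/(a^{N'}-1,T^N-1,(T+1)^N-1)\bigr|=o(\max\{N,N'\}^2).
\]
These are Problems 1 and 2 of \cite{CD}. By \cite[Proposition 4.3]{CD}, the condition on the codimension in Theorem \ref{thm:horizontal} cannot be weakened when $c=0$.

\subsection{Two open problems}

\medskip\noindent\textbf{Problem 1.} Can the bound in Theorem \ref{thm:ULIB} be improved to $O(\cC(\cH)^{d-\kappa})$ for some $\kappa>0$? Our method would require $D$ to grow like a power of $M$, and so would need polynomial bounds throughout the descent on $Y$.

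\medskip\noindent\textbf{Problem 2.} What is the correct statement for semiabelian schemes with non-constant extension class? Theorem \ref{thm:horizontal} does not depend on the group, but Proposition \ref{prop:invariant} uses the semisimplicity of monodromy, which fails for such families.

\end{document}
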